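\documentclass[11pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\W}{\mathbb W}
\newcommand{\OO}{\mathcal O}
\newcommand{\e}{\varepsilon}
\newcommand{\px}{\partial_x}
\newcommand{\pt}{\partial_t}
\DeclareMathOperator{\osc}{osc}
\title{\normalsize\MakeUppercase{Invariance of white noise for the modified Boussinesq equation}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
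\maketitle

\begin{abstract}
We solve the modified Boussinesq equation, which is the good Boussinesq equation in Miura variables, with white-noise initial data on the line and on the circle. The mean and variance are arbitrary. The solutions are global, are measurable functions of the data, and form a group that preserves white noise. They are the limits in probability of the Fourier--Galerkin approximations, without renormalization, and they are pathwise unique among solutions whose one-time laws are dominated by white noise. Such data are rougher than the scaling-critical Sobolev space, which lies one derivative below the well-posedness endpoint of the Boussinesq equation. The proof recovers every such solution from its data by iterating a B\"acklund transformation that preserves Wiener measure. It applies to the second flow of every modified Gelfand--Dickey hierarchy of order at least three.
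\end{abstract}

\section{Introduction}
The subject of this paper is the good Boussinesq equation
\begin{equation}\label{GB}
u_{tt}-u_{xx}+u_{xxxx}+(u^2)_{xx}=0
\end{equation}
on the line or a circle, written in the variables that factor its Lax operator as $(\px-q_3)(\px-q_2)(\px-q_1)$. The order of the operator plays almost no role in the proofs. We therefore fix $n\ge3$, read indices modulo $n$, and put
\[
V=\Bigl\{v\in\R^n:\sum_i v_i=0\Bigr\},\qquad (Sv)_i=v_{i+1}.
\]
Let $\Pi$ be the orthogonal projection onto $V$. The map $J=(S-I)^{-1}(S+I)$ is skew-symmetric on $V$. The equation for $q:\R^2\to V$ is
\begin{equation}\label{MB}
q_t=Jq_{xx}+\px\Pi(q^2),\qquad q^2=(q_1^2,\dots,q_n^2).
\end{equation}
This is the second flow of the modified Gelfand--Dickey hierarchy of order $n$.

For $n=3$, \eqref{MB} is the modified Boussinesq equation \cite{FG,CL}. The Miura map
\begin{equation}\label{miura}
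u(t,x)=\bigl[\tfrac12+2\px(q_3-q_1)-|q|^2\bigr](\sqrt3\,t,x)
\end{equation}
takes its smooth solutions to solutions of \eqref{GB}, and takes $q=(-\frac12,0,\frac12)$ to $u=0$. The substitution $q_j=-2\Re(e^{-2\pi ij/3}w)$ turns it into the quadratic derivative Schr\"odinger equation
\begin{equation}\label{qdNLS}
iw_t+\tfrac1{\sqrt3}w_{xx}+2i\bar w\bar w_x=0.
\end{equation}

The Hamiltonian of \eqref{GB} is unbounded below and has no normalizable Gibbs measure. On a circle, however, the conserved quantity $\int(\frac12-u)\,dx$ equals $\int|q|^2\,dx$, and its Gibbs measure in the variables $q$ is white noise. We construct the dynamics in this equilibrium state, in finite and infinite volume.

\subsection{Earlier results}
Kishimoto \cite{Kis} proved that \eqref{GB} is locally well-posed for $u\in H^{-1/2}$ and ill-posed below that space. Chen and Shan \cite{CS} obtained small-data global well-posedness at this endpoint on the line and, for zero mean, on the circle. Harrop-Griffiths \cite{HG} proved the result on the line independently. Large solutions may blow up \cite{KL}.

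Under \eqref{miura}, the endpoint corresponds to $q\in H^{1/2}$, and the scaling-critical space to $q\in H^{-1/2}$. Gr\"unrock \cite{Gr} proved global well-posedness of \eqref{qdNLS} in $L^2$ on both domains. Klaus \cite{Kl} obtained a priori estimates in $H^s(\R)$ for $-\frac12<s<0$. White noise belongs to $H^s_{\rm loc}$ only for $s<-\frac12$, and on the line it does not decay. It is thus out of reach even of a scaling-critical Sobolev theory.

The construction of invariant measures through Galerkin approximations was developed by Bourgain \cite{Bo}. For KdV, white noise is invariant on the circle \cite{QV,Oh} and, by work of Killip, Murphy, and Vi\c san \cite{KMV}, on the line. In that case white noise is locally smoother than the well-posedness threshold $H^{-1}$. Oh, Tzvetkov, and Wang \cite{OTW} treated a renormalized fourth-order Schr\"odinger equation on the circle. For the cubic Schr\"odinger equation, which has the same scaling as \eqref{qdNLS}, white noise is critical in the probabilistic scaling of Deng, Nahmod, and Yue \cite{DNY}. A strong solution on the circle is the subject of the very recent preprint \cite{NLS}. We know of no earlier result on white noise for \eqref{MB}.

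\subsection{Main results}
We work with a primitive $h$ of $q$, and set
\[
\phi_i=h_{i+1}-h_i,\qquad \theta_i=h_{i+1}+h_i,\qquad Z_i=e^{\phi_i}.
\]
For smooth $h$, the integrated equation $h_t=Jh_{xx}+\Pi(h_x^2)$ is equivalent to either of the systems
\begin{equation}\label{CH}
\pt\phi_i=\px^2\theta_i+\px\theta_i\,\px\phi_i,\qquad\qquad
\pt Z_i=\px(Z_i\,\px\theta_i).
\end{equation}

Fix $c\in V$ and $\sigma>0$. Let $h_0(x)=cx+\sigma B(x)$, where $B$ is a standard two-sided Brownian motion in $V$. For $0<L<\infty$, let $h_0^L$ agree with $h_0$ on $[-L/2,L/2]$ and have $L$-periodic increments. Put $h_0^\infty=h_0$. The law $\W_L$ of $h_0^L$ is a measure on
\[
\mathcal C=\{h\in C(\R;V):h(0)=0\},
\]
and $\px h_0^L$ is white noise with mean $c$ on $\mathbb T_L=\R/L\mathbb Z$ or on $\R$.

Under $\W_L$ the processes $\phi_i$ and $\theta_i$ are independent, because they are orthogonal components of $h$. The product in the second form of \eqref{CH} is therefore the derivative of a Wiener integral:
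\[
Z_i\,\px\theta_i=\px M_i,\qquad M_i(x)=\int_0^xZ_i\,d\theta_i.
\]

\begin{definition}\label{def}
Let $0<L\le\infty$. An \emph{admissible solution} is a random continuous field $h:\R^2\to V$ with two properties.
\begin{enumerate}
\item For every $T$ there is $C_T$ such that the law of $h(t,\cdot)-h(t,0)$ is at most $C_T\W_L$ whenever $|t|\le T$.
\item Almost surely, $\pt Z_i=\px^2M_i$ in $\mathcal D'(\R^2)$ for every $i$.
\end{enumerate}
\end{definition}

For $L<\infty$, let $P_{\le N}$ be the projection onto frequencies $|\xi|\le N$ on $\mathbb T_L$. The Galerkin approximation $h^{N,L}$ is the solution of
\begin{equation}\label{Gal}
h_t=Jh_{xx}+P_{\le N}\Pi(h_x^2),\qquad h_x(0,\cdot)=P_{\le N}\px h_0^L,\qquad h(0,0)=0.
\end{equation}
A superscript $\e$ denotes mollification in $x$ at scale $\e$.

\begin{theorem}\label{thm:line}
Let $L=\infty$. There is a Borel map $\mathcal S:\mathcal C\to C(\R^2;V)$ such that $h=\mathcal Sh_0$ is an admissible solution with $h(0,\cdot)=h_0$, and the following hold.
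\begin{enumerate}
\item The maps $\Phi^th_0=h(t,\cdot)-h(t,0)$ preserve $\W_L$. For all $s,t\in\R$, $\Phi^{t+s}=\Phi^t\Phi^s$ almost surely. In particular, $q=\px h$ is white noise at every time.
\item Every admissible solution $\hat h$ with $\hat h(0,0)=0$, on any probability space, satisfies $\hat h=\mathcal S(\hat h(0,\cdot))$ almost surely.
\item If $N_k\to\infty$ and $L_k\to\infty$, at any relative rate, then
\[
h^{N_k,L_k}\longrightarrow h\quad\text{in probability in }C([-T,T];C^\alpha[-R,R])
\]
for all $T,R>0$ and $0<\alpha<\frac12$.
\item If $n$ is odd, in particular if $n=3$, then
\[
q_t=Jq_{xx}+\lim_{\e\to0}\px\Pi\bigl((q^\e)^2\bigr).
\]
The limit exists in $L^2(\mathbb P)$ after pairing with any function in $C_c^\infty(\R^2)$.
\end{enumerate}
\end{theorem}

\begin{remark}
The uniqueness class restricts only the one-time laws, as in the theory of regular Lagrangian flows \cite{Am}. No assumption is made on the joint law at different times, and the solution is not assumed to be a function of its data.
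\end{remark}

The data may also contain a deterministic profile of any size.

\begin{corollary}
Let $f\in L^2(\R;V)$. With $h_0$ replaced by $h_0+\int_0^xf$, the convergence in Theorem~\ref{thm:line}(3) still holds. The limit solves $\pt Z_i=\px^2M_i$, and the law of $q(t)$ is equivalent to white noise for every $t$.
\end{corollary}
\begin{proof}
By the Cameron--Martin theorem, the new initial law is equivalent to $\W_\infty$. Almost sure statements and convergence in probability are unchanged, and $\Phi^t$ preserves $\W_\infty$.
\end{proof}

\begin{theorem}\label{thm:circle}
Let $0<L<\infty$. All assertions of Theorem~\ref{thm:line} hold for a map $\mathcal S_L$, with $h_0^L$ in place of $h_0$ and with $L_k=L$ in part (3). As $L\to\infty$, $\mathcal S_Lh_0^L\to\mathcal Sh_0$ in the sense of part (3).
\end{theorem}

\begin{remark}
For these solutions the Lax operator is defined by $\px-q_i=e^{h_i}\px e^{-h_i}$. Proposition~\ref{prop:lax} shows that it evolves according to the Lax pair, and in this sense \eqref{GB} is solved. The field $u$ in \eqref{miura} contains the square of white noise, and we do not construct it as a distribution. Part (3) concerns Galerkin approximations. We make no claim about exact solutions with mollified data.
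\end{remark}

\subsection{Proof strategy}
The main step is uniqueness. For each $\kappa\ge1$ there is a B\"acklund transformation $h\mapsto\tilde h$, built from the positive solution of the spectral problem. It preserves $\W_L$. This is a cyclic version of the Brownian Burke theorem of O'Connell and Yor \cite{OY}; related invariance properties appear in \cite{CGS,CrS}. We show that the transformation also maps admissible solutions to admissible solutions. It can therefore be iterated indefinitely with no loss in any estimate.

For large $\kappa$, one step resembles a translation composed with the flow for time $-1/(2\kappa^2)$. Formally this goes back to Miwa \cite{Mi}. The iterates take the place of the commuting Hamiltonian flows of Killip and Vi\c san \cite{KV}, which were used in \cite{KMV,CS}.

To make the comparison, we take the logarithms $y,z$ of positive solutions at two spectral parameters and follow the unparametrized plane curve $x\mapsto(z,y)$. Jerrard and Smets \cite{JS} treated the binormal flow from a similar viewpoint. The white noise in the time derivative is tangent to our curve, so it drops out. The area swept by the flow and the area swept by a B\"acklund step are both given by explicit continuous densities, and these agree to leading order. This determines the solution up to a translation, which Gronwall's inequality removes.

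Existence follows from compactness and uniqueness, as for energy solutions of the KPZ equation \cite{GP}. The Galerkin system is not known to be integrable, but it preserves the truncated white noise. Its defect in the second form of \eqref{CH} is small at each fixed time.

\subsection{Notation}
Fix an even $\rho\in C_c^\infty(-1,1)$ with $\rho\ge0$ and $\int\rho=1$. Put $\rho_\e=\e^{-1}\rho(\cdot/\e)$ and $f^\e=\rho_\e*f$. For a random variable, $X=\OO(A)$ means $\|X\|_{L^p(\mathbb P)}\le C_pA$ for every $p<\infty$. Constants may depend on $n,c,\sigma$ and on a positive lower bound for $L$.

Quotients and logarithms of vectors are taken componentwise, and $\osc v=\max v_i-\min v_i$. We write $\mathsf Z$ and $\mathsf M$ for the matrices with $Z_i$ and $M_i$ in position $(i,i+1)$ and zeros elsewhere. Adding a constant to $h$ conjugates both by one positive diagonal matrix. Set
\[
H(x)=2+[h]_{C^{1/3}[x-1,x]}.
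\]
Under $\W_L$ the increments are stationary and $H$ has Gaussian tails. Hence
\begin{equation}\label{Hmax}
\sup_{|x|\le R}H(x)=\OO(\log R),\qquad R\ge2.
\end{equation}

Section~\ref{sec:prelim} collects fixed-time estimates. Section~\ref{sec:back} treats the B\"acklund transformation, and Section~\ref{sec:lax} shows that it commutes with the evolution. Uniqueness is proved in Section~\ref{sec:unique}, and the flow is constructed in Section~\ref{sec:flow}. The line and the circle are handled together, with all functions regarded as functions on $\R$.

\section{Preliminaries}\label{sec:prelim}
This section concerns a single time. We specify the products that involve white noise and then study positive solutions of the spectral problem.

\subsection{Products with white noise}
A pathwise version of $M_i$ will be convenient. Let $\mathcal G$ be the Borel set of $h\in C(\R;V)$ for which
\begin{equation}\label{Mdef}
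M_i(x)=\lim_{\e=2^{-k}\to0}\int_0^xZ_i\,\px\theta_i^\e\,dx'
\end{equation}
exists locally uniformly for every $i$. This set is invariant under translations, and $\px M_i$ translates with $h$.

\begin{lemma}\label{lem:prod}
Let $h$ have law $\W_L$ and fix $R$. Then $h\in\mathcal G$ almost surely, the limit \eqref{Mdef} is the Wiener integral, and
\begin{equation}\label{Mbound}
\sup_{|x|\le R}|M_i|=\OO(1),\qquad
\sup_{|x|\le R}\Bigl|M_i(x)-\int_0^xZ_i\,\px\theta_i^\e\Bigr|=\OO(\e^{1/4}).
\end{equation}
Moreover, the functions
\[
K_i^\e=\px(Z_i^\e Z_{i+1}^\e)+Z_{i+1}^\e\,\px M_i^\e-Z_i^\e\,\px M_{i+1}^\e
\]
satisfy $\int_0^xK_i^\e\to0$ in $L^2(\mathbb P)$, uniformly for $|x|\le R$.
\end{lemma}
\begin{proof}
Given $\phi_i$, the Wiener integral $\int F\,d\theta_i$ of a function $F$ supported in a fixed interval is Gaussian, with mean and standard deviation $\lesssim\|F\|_2$. Take $F=\mathbf 1_{[0,x]}Z_i$. The difference in \eqref{Mbound} is $\int(F-F^\e)\,d\theta_i=\OO(\e^{1/2})$. Its increments, and those of $M_i$, are $\OO(|x-x'|^{1/2})$. Kolmogorov's criterion gives \eqref{Mbound}, and the Borel--Cantelli lemma gives $h\in\mathcal G$.

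For the last assertion it suffices to work on intervals shorter than $L/2$. After normalization at the left end, $Z=Z_j$ and $M=M_i$ are It\^o processes whose coefficients have all moments. We recall why $\int Z^\e dM^\e\to\int Z\circ dM$. Put $N_x(x')=\int_{-\infty}^{x'}\rho_\e(x-\cdot)\,dM$. It\^o's product formula gives
\[
Z(x'')\,\px M^\e(x)=\int Z(x'\wedge x'')\,dN_x(x')+\int_{-\infty}^{x''}N_x\,dZ+\int_{-\infty}^{x''}\rho_\e(x-\cdot)\,d[Z,M].
\]
Multiply by $\rho_\e(x-x'')$ and integrate in $x''$ and $x$. By the stochastic Fubini theorem and the It\^o isometry, the three terms converge in $L^2(\mathbb P)$ to $\int Z\,dM$, to $0$, and to $\frac12[Z,M]$, uniformly in the endpoints.

Since $[\phi_i,\theta_i]=0$, we have $dM_i=Z_i\circ d\theta_i$. Also $\theta_{i+1}-\theta_i=\phi_i+\phi_{i+1}$. Consequently
\[
Z_{i+1}\circ dM_i-Z_i\circ dM_{i+1}=-d(Z_iZ_{i+1}),
\]
which is the required cancellation.
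\end{proof}

If $h$ is an admissible solution, Fubini's theorem shows that almost surely $h(t,\cdot)\in\mathcal G$ for almost every $t$, and that $\sup_{|x|\le R}|M_i(t,x)|$ is locally integrable in $t$.

Suppose that $g$ and $g_x$ are continuous on $\R^2$ and that $F\in L^1_{\rm loc}$. We set $g\,\px F=\px(gF)-g_xF$. With this convention the chain rule
\begin{equation}\label{chain}
\pt\Psi(y)=\nabla\Psi(y)\cdot\pt y
\end{equation}
holds for smooth $\Psi$ whenever $y$ and $y_x$ are continuous and $y_t\in\px L^1_{\rm loc}+L^1_{\rm loc}$. Indeed, after mollification of $y$, both $\nabla\Psi(y)$ and its $x$-derivative converge locally uniformly.

\subsection{Positive solutions of the spectral problem}
For $\lambda\ge1$ and continuous $h$, consider
\begin{equation}\label{spec}
\px Y=\lambda\mathsf ZY.
\end{equation}
The function $\psi=e^{h_1}Y_1$ then satisfies $(\px-q_n)\cdots(\px-q_1)\psi=\lambda^n\psi$. For $x>x'$, the transfer matrix $T(x,x')$ has positive entries, and they increase with each $Z_i$. For a positive solution put
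\begin{equation}\label{adef}
y=\log Y,\qquad a_i=\px y_i=\lambda Z_ie^{y_{i+1}-y_i},\qquad\beta=\log(a/\lambda).
\end{equation}
Then $\prod a_i=\lambda^n$, $\beta$ takes values in $V$, and
\begin{equation}\label{ric}
d\beta=(S-I)(dh+a\,dx),\qquad a=\lambda e^\beta.
\end{equation}
Conversely, every $V$-valued solution of \eqref{ric} comes from a positive solution of \eqref{spec}. In particular, solutions of \eqref{ric} do not explode as $x$ increases.

We use the inequalities of Birkhoff \cite{Bi} and Hopf \cite{Ho}. For a matrix $T$ with positive entries, let
\[
\Delta(T)=\max_{i,j,k,l}\log\frac{T_{ik}T_{jl}}{T_{il}T_{jk}},\qquad\tau(T)=\tanh\frac{\Delta(T)}4<1.
\]
Then for $Y,Y'>0$ and $W\in\R^n$,
\begin{equation}\label{BH}
\osc\log\frac{TY'}{TY}\le\min\Bigl\{\Delta(T),\ \tau(T)\osc\log\frac{Y'}Y\Bigr\},\qquad
\osc\frac{TW}{TY}\le\tau(T)\osc\frac WY.
\end{equation}
The number $\Delta(T(k,k-1))$ is bounded in terms of $\lambda$ and $H(k)$. Under $\W_L$, almost surely $H(k)$ is bounded along a sequence of integers tending to $-\infty$. Hence
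\begin{equation}\label{forget}
\prod_{k\le k_0}\tau(T(k,k-1))=0\quad\text{for all }k_0\in\mathbb Z\text{ and }\lambda\ge1.
\end{equation}

\begin{lemma}\label{lem:pos}
If \eqref{forget} holds, then \eqref{spec} has a positive solution $Y^\lambda$ on $\R$, unique up to a factor. Solutions that are positive on $[-m,\infty)$ converge to it, after normalization, as $m\to\infty$.

For any continuous $h$ and any solution that is positive on $[x-1,x]$,
\begin{equation}\label{beta}
e^{|\beta_i(x)|}\le CH(x)^C,\qquad|\beta_i(x)|\le C\lambda^{-1/4}H(x)^C,
\end{equation}
where $C$ depends only on $n$.
\end{lemma}
\begin{proof}
The cones $T(0,-m)[0,\infty)^n$ are closed and nested. By \eqref{BH} and \eqref{forget}, they shrink to a single ray. This ray gives a nonzero nonnegative solution on $\R$, and any such solution is positive.

For \eqref{beta} we may assume $h(x)=0$, so that $|\beta_i(x)|\le\osc y(x)$. Let $\ell=\min(\lambda^{-1},H^{-3})$. On $[x-\ell,x]$ we have $|\phi_i|\le2$. The entries of $T(x,x-\ell)$ therefore lie between $C^{-1}(\lambda\ell)^{n-1}$ and $C$. Since $\lambda\ell\ge H^{-3}$, the first bound follows.

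The second bound follows from the first unless $\delta=H\lambda^{-1/4}\le1$. In that case $|\phi_i|\le2\delta$ on $[x-\lambda^{-3/4},x]$. This interval contains $k=\lfloor\lambda^{1/4}\rfloor$ consecutive intervals of length $1/\lambda$ ending at $x$. On each of them, the transfer matrix agrees entrywise with $e^S$ up to a factor $e^{C\delta}$. The matrix $e^S$ has the eigenvector $(1,\dots,1)$. By \eqref{BH}, the values $o_j$ of $\osc y$ at the right endpoints satisfy
\[
o_1\le C,\qquad o_{j+1}\le\tau(e^S)o_j+C\delta.
\]
Thus $o_k\lesssim\tau(e^S)^k+\delta\lesssim\delta$.
\end{proof}

From now on, $y^\lambda,a^\lambda,\beta^\lambda$ denote the quantities \eqref{adef} for $Y^\lambda$.

\section{The B\"acklund transformation}\label{sec:back}
We define the transformation on a single path, compute its action on positive solutions, and prove that it preserves $\W_L$.

\subsection{Algebraic identities}
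Fix $\kappa\ge1$ and write $a=a^\kappa$. Define
\begin{equation}\label{Bdef}
\tilde h=h+\beta^\kappa,\qquad\text{that is,}\qquad\tilde h_i=h_{i+1}+y^\kappa_{i+1}-y^\kappa_i.
\end{equation}
A tilde marks quantities belonging to $\tilde h$. Put $D_i=Y_i^\kappa/(\kappa Y_{i+1}^\kappa)$, and let $\mathsf D$ have $D_i$ in position $(i,i+1)$ and zeros elsewhere. Then
\begin{equation}\label{Dx}
Z_i=D_ia_i,\qquad\tilde Z_i=D_ia_{i+1},\qquad
\px\mathsf D=\mathsf Z-\tilde{\mathsf Z},\qquad\mathsf D\mathsf Z=\tilde{\mathsf Z}\mathsf D.
\end{equation}
The quotient $\tilde Z_i/Z_{i+1}=D_i/D_{i+1}$ and the difference $\tilde\theta_i-\theta_{i+1}=y^\kappa_{i+2}-y_i^\kappa$ are $C^1$. It follows from \eqref{Mdef} that $h\in\mathcal G$ implies $\tilde h\in\mathcal G$, with
\begin{equation}\label{Mtilde}
\px\tilde M_i=\frac{D_i}{D_{i+1}}\,\px M_{i+1}+\tilde Z_i(a_{i+2}-a_i).
\end{equation}

\begin{lemma}\label{lem:order}
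Assume \eqref{forget}, let $1\le\lambda<\kappa$, and put $r_i^\lambda=a_i^\lambda/a_i^\kappa$. Then $r_i^\lambda<1$, and
\begin{equation}\label{Ytilde}
\tilde Y^\lambda=(I-\lambda\mathsf D)Y^\lambda,\qquad\tilde y_i^\lambda=y_i^\lambda+\log(1-r_i^\lambda),
\end{equation}
is a positive solution of \eqref{spec} for $\tilde h$. If $\lambda\le2$ and $\kappa\ge4$, then pointwise
\begin{equation}\label{rbound}
r_i^\lambda\le C\kappa^{-1}H^C,\qquad(1-r_i^\lambda)^{-1}\le C(H\tilde H)^C.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{Dx}, $I-\lambda\mathsf D$ maps solutions for $h$ to solutions for $\tilde h$. This remains true on a half-line if any positive solution there is used in place of $Y^\kappa$.

Take solutions for $\lambda$ and $\kappa$ with the same positive value at $-m$. Then $r_i^\lambda(-m)=\lambda/\kappa$, so the transformed solution is positive at $-m$, and hence on $[-m,\infty)$. Letting $m\to\infty$ gives $\tilde Y^\lambda\ge0$ on $\R$. Since $\prod r_i^\lambda=(\lambda/\kappa)^n<1$, this solution is nonzero, and so it is positive.

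The first bound in \eqref{rbound} follows from \eqref{beta}. For the second, note that $\min_ir_i^\lambda\le\frac12$ and
\[
\frac{1-r_{i+1}^\lambda}{1-r_i^\lambda}=\frac{\tilde a_i^\lambda\,a_i^\kappa}{a_i^\lambda\,a_{i+1}^\kappa}.
\]
Now apply \eqref{beta} to $h$ and to $\tilde h$.
\end{proof}

\subsection{Invariance of Wiener measure}
On the line, invariance comes from reversing the diffusion \eqref{ric}. On the circle we also need the equality of two Jacobians.

\begin{proposition}\label{prop:burke}
Let $0<L\le\infty$. If $h$ has law $\W_L$, then so does $\tilde h-\tilde h(0)$.
\end{proposition}
\begin{proof}
By \eqref{ric} and \eqref{Bdef}, $\beta=\beta^\kappa$ satisfies both
\begin{equation}\label{two}
d\beta=(S-I)(dh+a\,dx)\qquad\text{and}\qquad d\beta=(I-S^{-1})(d\tilde h+a\,dx).
\end{equation}
Read from right to left, the second equation is the first with $S^{-1}$ in place of $S$. It therefore does not explode in that direction. The increments of $h$ and of $\tilde h$ are both determined by the path $\beta$.

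\emph{A finite interval.} On $V$ put
\[
U(b)=c\cdot b+\kappa\sum_ie^{b_i},\qquad\pi(b)=\mathrm{const}\cdot e^{-U(b)/\sigma^2},\qquad\int_V\pi=1.
\]
Then $\nabla U(\beta)=c+\Pi a$. Let $\mathbb Q$ be the law of $b+\sigma(S-I)B$ on $[0,\ell]$, where $b$ has Lebesgue measure. It is unchanged by reversal of the interval and by replacing $S$ with $S^{-1}$.

Solve the first equation in \eqref{two} with $h$ distributed as $h_0$ and a Lebesgue initial value. There is no explosion, so Girsanov's formula applies. The resulting measure has the density
\[
\exp\Bigl(\sigma^{-2}\int_0^\ell\nabla U\cdot(S-I)^{-1}\circ d\beta
+\int_0^\ell\Bigl[\tfrac12\sum_ia_i-\tfrac1{2\sigma^2}|\nabla U|^2\Bigr]dx\Bigr)
\]
with respect to $\mathbb Q$. The Stratonovich correction was computed from $\operatorname{tr}[\operatorname{diag}(a)(S^{\pm1}-I)]=-\sum a_i$.

Solve the second equation with $\tilde h$ distributed as $h_0$ and a Lebesgue terminal value. The density is the same, except that $(S-I)^{-1}$ is replaced by $-(S^{-1}-I)^{-1}$. Since
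\[
(S-I)^{-1}+(S^{-1}-I)^{-1}=-I\quad\text{on }V,
\]
the first density divided by the second is $\pi(\beta(\ell))/\pi(\beta(0))$. Hence the first equation with initial law $\pi$ and the second with terminal law $\pi$ produce the same law on paths.

\emph{The line.} It follows that $\pi$ is invariant for the first equation. For the stationary solution on $\R$, both $h$ and $\tilde h$ are Brownian motions with drift $c$ and variance $\sigma^2$. By Lemma~\ref{lem:pos}, this stationary solution is $\beta^\kappa$.

\emph{The circle.} Take $\ell=L$. For fixed $h$, the map $\beta(0)\mapsto\beta(L)$ is a strict contraction for the norm $\osc(S-I)^{-1}b$, by \eqref{BH}. Let $\mathcal M$ be its derivative. Then
\[
\beta(0)\longmapsto v=\beta(L)-\beta(0)
\]
is a diffeomorphism of $V$ with Jacobian $|\det(I-\mathcal M)|$. Write $\beta_v$ for the solution with increment $v$. Define $\tilde{\mathcal M}$ and $\tilde\beta_v$ in the same way from the map $\beta(L)\mapsto\beta(0)$ at fixed $\tilde h$.

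Along a given path $\beta$, the two linearized equations are
\[
\eta'=(S-I)\operatorname{diag}(a)\eta,\qquad\tilde\eta'=(I-S^{-1})\operatorname{diag}(a)\tilde\eta.
\]
They conserve the nondegenerate pairing $(S-I)^{-1}\eta\cdot\tilde\eta$ on $V$. Thus $\mathcal M$ and $\tilde{\mathcal M}$ are adjoint for this pairing, and $\det(I-\mathcal M)=\det(I-\tilde{\mathcal M})$.

Let $G\ge0$ be a bounded continuous function of the path that vanishes for large $|\beta(0)|$. Let $0\le g\in C_c(V)$. Apply the equality of path laws to $Gg(v)|\det(I-\mathcal M)|/\pi(\beta(0))$ and change variables. This gives
\[
\int g(v)\,\E G(\beta_v)\,dv=\int g(v)\,\E\Bigl[G(\tilde\beta_v)\frac{\pi(\tilde\beta_v(L))}{\pi(\tilde\beta_v(0))}\Bigr]dv.
\]
Both expectations are continuous in $v$, so they agree at $v=0$. Thus $\beta_0$ and $\tilde\beta_0$ have the same law. The periodic extension of $\beta_0$ is $\beta^\kappa$, by Lemma~\ref{lem:pos}. Since $\beta$ determines the increments of $\tilde h$, these have law $\W_L$.
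\end{proof}

\section{The Lax pair and commutation}\label{sec:lax}
We now derive the time part of the Lax pair from Definition~\ref{def}. It implies that the class of admissible solutions is closed under \eqref{Bdef}.

\subsection{Evolution of the positive solution}
The local Lax equation follows by mollification. The contraction inequalities show that no boundary term enters from $x=-\infty$.

\begin{proposition}\label{prop:lax}
Let $h$ be an admissible solution and $\lambda\ge1$. Almost surely there is a continuous positive function $Y^\lambda$ on $\R^2$ with $Y_1^\lambda(0,0)=1$ and
\begin{equation}\label{lax}
\px Y^\lambda=\lambda\mathsf ZY^\lambda,\qquad\pt Y^\lambda=\mathsf AY^\lambda,\qquad
\mathsf A=\lambda\,\px\mathsf M+\lambda^2\mathsf Z^2.
\end{equation}
Equivalently, with $g_i^\lambda=\lambda Y_{i+1}^\lambda/Y_i^\lambda$,
\begin{equation}\label{ylax}
\px y_i^\lambda=g_i^\lambda Z_i,\qquad\pt y_i^\lambda=g_i^\lambda\,\px M_i+a_i^\lambda a_{i+1}^\lambda.
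\end{equation}
\end{proposition}
\begin{proof}
We compute the evolution of a solution started near $x=-m$, bound its defect in \eqref{lax}, and let $m\to\infty$.

\emph{The local identity.} Let $T^\e$ be the transfer matrix of $\lambda\mathsf Z^\e$, and put $\mathsf A^\e=\lambda\px\mathsf M^\e+\lambda^2(\mathsf Z^\e)^2$. Since $\pt\mathsf Z^\e=\px^2\mathsf M^\e$,
\[
\px\mathsf A^\e+\lambda[\mathsf A^\e,\mathsf Z^\e]-\lambda\pt\mathsf Z^\e=\lambda^2\mathsf K^\e,
\]
where $\mathsf K^\e$ has $K_i^\e$ in position $(i,i+2)$ and zeros elsewhere. Duhamel's formula gives
\[
\pt T^\e(x,x')=\mathsf A^\e(x)T^\e(x,x')-T^\e(x,x')\mathsf A^\e(x')
-\lambda^2\int_{x'}^xT^\e(x,s)\mathsf K^\e(s)T^\e(s,x')\,ds.
\]
Because $h$ is continuous, $T^\e$ and its first spatial derivatives converge locally uniformly. By Lemma~\ref{lem:prod}, along a subsequence, $\int_0^x\mathsf K^\e\to0$ in $L^1_{\rm loc}(\R^2)$ almost surely. The last term therefore tends to zero after one integration by parts.

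Let $e_1$ be the first basis vector and set
\[
Y^m=\int\rho(x'+m+2)\,T(x,x')e_1\,dx',\qquad
W^m=\int\rho(x'+m+2)\,T(x,x')\mathsf A(x')e_1\,dx'.
\]
We have shown that $\pt Y^m=\mathsf AY^m-W^m$. Both vectors solve \eqref{spec}, and $Y^m>0$ for $x\ge-m-1$.

\emph{The defect at $x=-m$.} Put $R^m=W^m/Y^m$. We claim that $R^m(t,-m)=\OO(1)$, uniformly in $m$ and locally uniformly in $t$. This quotient is unchanged when a constant is added to $h$, so we may assume $h(t,-m)=0$.

Let $\mathcal N$ be the least number of intervals into which $[-m-3,-m]$ can be divided so that the range of $h(t,\cdot)$ on each has diameter at most one. On each such interval, $e^{h(x)}T(x,x')e^{-h(x')}$ is bounded by a constant depending on $\lambda$; here the exponentials are diagonal matrices. Thus, for $x'\in[-m-3,-m-1]$, the entries of $T(-m,x')$ are at most $C^{\mathcal N}$. They are at least $C^{-\mathcal N}$, as one sees by keeping one term of the Peano series. Integrating the factor $\px\mathsf M$ by parts gives
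\[
|R^m(t,-m)|\le C^{\mathcal N}\Bigl(1+\sup_{[-m-3,-m]}|\mathsf M-\mathsf M(-m)|\Bigr).
\]
The variable $\mathcal N$ has all exponential moments. Indeed, if $\tau_j$ are the successive times needed by $h_0$ to move a distance $\frac12$, then
\[
\mathbb P(\tau_1+\dots+\tau_k\le\ell)\le e^{s\ell}(\E e^{-s\tau_1})^k\quad\text{for every }s>0.
\]
On the circle, apply this to finitely many intervals shorter than $L$. The claim now follows from \eqref{Mbound}.

\emph{The limit.} For $x>x'\ge-m$, each component of $R^m(x)$ is a convex combination of the components of $R^m(x')$. Fix an integer $k_0\le0$. By \eqref{BH},
\[
\sup_{x\ge k_0}|R_i^m(t,x)-R_1^m(t,0)|\le\osc R^m(t,-m)\prod_{-m<k\le k_0}\tau(T(k,k-1)).
\]
By \eqref{forget} and the Cauchy--Schwarz inequality, the expectation of the right side tends to zero, locally uniformly in $t$. Define
\[
y_i^m=\log Y_i^m-\log Y_1^m(0,0)+\int_0^tR_1^m(s,0)\,ds.
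\]
By \eqref{chain}, $y^m$ satisfies \eqref{ylax} for $x>-m$, except for the error $R_1^m(t,0)-R_i^m$ in the second equation. Along a subsequence, this error tends to zero in $L^1_{\rm loc}(\R^2)$ almost surely.

The entries of $T(x,x-1)$ are positive and continuous in $(t,x)$. Hence the ratios $Y^m_{i+1}/Y_i^m$ and their $x$-derivatives are locally bounded, uniformly in $m$. By Lemma~\ref{lem:pos}, these ratios converge in $C^1_{\rm loc}(\R)$ for $t=0$ and for almost every $t$. Dominated convergence in \eqref{ylax} shows that $\int fy^m\,dx$ converges locally uniformly in $t$ for every test function $f$. Since $\px y^m$ is locally bounded, $y^m$ converges locally uniformly. The limit satisfies \eqref{ylax}.
\end{proof}

\subsection{Commutation with the B\"acklund transformation}

\begin{proposition}\label{prop:commute}
Let $h$ be an admissible solution, and define $\tilde h$ by \eqref{Bdef} using Proposition~\ref{prop:lax}. Then $\tilde h$ is an admissible solution with the same constants $C_T$. If $1\le\lambda<\kappa$ and $Y^\lambda$ is a continuous positive solution of \eqref{lax}, then $(I-\lambda\mathsf D)Y^\lambda$ is a continuous positive solution of \eqref{lax} for $\tilde h$.
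\end{proposition}
\begin{proof}
The field $\tilde h$ is continuous, and Proposition~\ref{prop:burke} gives the bound on its one-time laws. Since $g_i^\kappa=1/D_i$, equations \eqref{chain}, \eqref{ylax}, and \eqref{Mtilde} give
\[
\pt D_i=\px M_i-\frac{D_i}{D_{i+1}}\px M_{i+1}+D_ia_{i+1}(a_i-a_{i+2})=\px(M_i-\tilde M_i).
\]
Together with $\tilde Z_i=Z_i-\px D_i$, this yields $\pt\tilde Z_i=\px^2\tilde M_i$.

For the second assertion we check that
\[
-\lambda\pt\mathsf D+(I-\lambda\mathsf D)\mathsf A=\tilde{\mathsf A}(I-\lambda\mathsf D).
\]
The terms of order $\lambda$ agree by the identity just proved. Those of order $\lambda^3$ agree by \eqref{Dx}. At order $\lambda^2$ we need
\[
Z_iZ_{i+1}-D_i\,\px M_{i+1}=\tilde Z_i\tilde Z_{i+1}-D_{i+1}\,\px\tilde M_i,
\]
which follows from \eqref{Dx} and \eqref{Mtilde}.

Lemma~\ref{lem:order} gives positivity for almost every $t$, and continuity gives nonnegativity for every $t$. At each time the solution is nonzero, because $\prod r_i^\lambda<1$. It is therefore positive.
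\end{proof}

\section{Two-parameter identities and uniqueness}\label{sec:unique}
In this section $h$ is an admissible solution, $\lambda=1$, $\mu=2$, and $\kappa\ge4$. We compare the flow with the B\"acklund transformation and then recover $h$ from its initial value.

\subsection{The swept area}
Fix an index $i$ and $\chi\in C_c^\infty(\R)$. Write $y=y_i^\lambda$ and $z=y_i^\mu$, and define
\[
\mathcal I=\int\chi(z)\,y\,z_x\,dx,\qquad
\mathcal J=\int\chi(z)\,a_i^\lambda a_i^\mu(a_{i+1}^\lambda-a_{i+1}^\mu)\,dx.
\]
If $z$ maps $\R$ onto $\R$, then $\mathcal I$ is the pairing of $\chi$ with $y\circ z^{-1}$. The transformed quantity $\tilde{\mathcal I}$ is formed from \eqref{Ytilde}.

\begin{lemma}\label{lem:area}
Let $\operatorname{supp}\chi\subset(-A,A)$. Suppose that $\pm z\ge A$ and $\pm\tilde z\ge A$ whenever $\pm x\ge R$ and $|t|\le T$. Put $\mathcal H(t)=\sup_{|x|\le R}H\tilde H$. Then $\mathcal I$ is absolutely continuous on $[-T,T]$, and
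\begin{equation}\label{area}
\frac{d\mathcal I}{dt}=\mathcal J,\qquad|\mathcal J|\le C\mathcal H^C,\qquad
\Bigl|\tilde{\mathcal I}-\mathcal I+\frac{\mathcal J}{2\kappa^2}\Bigr|\le C\kappa^{-9/4}\mathcal H^C.
\end{equation}
The constant depends only on $n$ and $\chi$.
\end{lemma}
\begin{proof}
For a family depending regularly on a parameter $s$, integration by parts gives
\begin{equation}\label{var}
\frac d{ds}\int\chi(z)\,y\,z_x\,dx=\int\chi(z)(y_sz_x-z_sy_x)\,dx.
\end{equation}
We use this once for the flow and once for the transformation.

\emph{The flow.} Apply \eqref{var} to $y^\e$ and $z^\e$. Let $\omega_\e(t)$ be the modulus of continuity of $M_i(t,\cdot)$ on $[-R-2,R+2]$ at scale $\e$. It tends to zero in $L^1(-T,T)$. For $g=g_i^\lambda$ or $g=g_i^\mu$, both $g$ and $g_x$ are continuous. Hence, on the region of integration,
\[
|(g\,\px M_i)^\e-g\,\px M_i^\e|\lesssim\omega_\e,\qquad
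|(gZ_i)^\e-gZ_i^\e|\lesssim\e,\qquad|\px M_i^\e|\lesssim\e^{-1}\omega_\e,
\]
with random constants independent of $t$ and $\e$. It follows that
\[
\bigl|(g_i^\lambda\px M_i)^\e(g_i^\mu Z_i)^\e-(g_i^\mu\px M_i)^\e(g_i^\lambda Z_i)^\e\bigr|\lesssim\omega_\e.
\]
So the terms of \eqref{ylax} that contain $M_i$ cancel in the limit. What remains is $\mathcal J$. The bound on $\mathcal J$ follows from \eqref{beta} and $\int|\chi(z)|a_i^\mu\,dx=\|\chi\|_1$.

\emph{The transformation.} For $0\le s\le1$ put
\[
y^{[s]}=y+\log(1-sr_i^\lambda),\qquad z^{[s]}=z+\log(1-sr_i^\mu).
\]
Since $z^{[s]}$ lies between $\tilde z$ and $z$, the integrand stays supported in $|x|\le R$. From $\px\log r_i^\lambda=a_i^\kappa-a_i^\lambda-a_{i+1}^\kappa+a_{i+1}^\lambda$ we get
\[
\partial_sy^{[s]}=-\frac{r_i^\lambda}{1-sr_i^\lambda},\qquad
\px y^{[s]}=\frac{r_i^\lambda}{1-sr_i^\lambda}\bigl[(1-s)a_i^\kappa+s(a_{i+1}^\kappa-a_{i+1}^\lambda)\bigr].
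\]
The same formulas hold for $z^{[s]}$ with $\mu$ in place of $\lambda$. Therefore \eqref{var} gives the exact identity
\[
\tilde{\mathcal I}-\mathcal I=-\frac1{\kappa^2}\int_0^1s\int
\frac{\chi(z^{[s]})\,e^{-2\beta_i^\kappa}}{(1-sr_i^\lambda)(1-sr_i^\mu)}\,
a_i^\lambda a_i^\mu(a_{i+1}^\lambda-a_{i+1}^\mu)\,dx\,ds.
\]
By \eqref{beta} and \eqref{rbound}, the fraction differs from $\chi(z)$ by at most $C\kappa^{-1/4}\mathcal H^C$. Both vanish unless $|z|\le C\mathcal H^C$. Using $a_i^\mu\,dx=dz$ once more gives the last bound in \eqref{area}.
\end{proof}

\subsection{Approximation by B\"acklund iterates}
We now sum the one-step comparison. Averaging over a short time interval avoids any need for continuity of $\mathcal J$.

\begin{proposition}\label{prop:approx}
Fix $t_*>0$. For a large integer $m$, let $\kappa=\sqrt{m/(2t_*)}$. Let $\mathcal I_j$ be the value of $\mathcal I$ after $j$ transformations with parameter $\kappa$. Then
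\[
\mathcal I_m(0)\longrightarrow\mathcal I_0(-t_*)\quad\text{in probability as }m\to\infty.
\]
Moreover, $z(-t_*,\cdot)$ is almost surely a $C^1$ diffeomorphism of $\R$.
\end{proposition}
\begin{proof}
Put $T=t_*+1$ and $R=\kappa^4+2$. A subscript or superscript $j$ refers to the $j$th iterate. By Proposition~\ref{prop:commute}, all iterates are admissible with the same constant $C_T$.

\emph{Localization.} Let $\langle z\rangle_\pm=\int\rho(x\mp(R-1))\,z\,dx$. By \eqref{beta}, \eqref{Mbound}, \eqref{ylax}, and \eqref{rbound},
\[
\pt\langle z^{(j)}\rangle_\pm=\OO(1),\qquad\langle z^{(j+1)}-z^{(j)}\rangle_\pm=\OO(1),
\]
uniformly in $j$, $\kappa$, and $|t|\le T$. Hence
\[
\E\max_{j\le m+1}\,\sup_{|t|\le T}\bigl|\langle z^{(j)}\rangle_\pm(t)-\langle z\rangle_\pm(0)\bigr|\lesssim\kappa^2.
\]
On an interval of length $\kappa^4$, at time zero, we have
\[
\int a_i^\mu\cdot\int(a_i^\mu)^{-1}\ge\kappa^8,\qquad\E\int(a_i^\mu)^{-1}\lesssim\kappa^4.
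\]
Thus $\pm[z(0,\pm\kappa^4)-z(0,0)]\ge\kappa^3$ with probability tending to one. Each $z^{(j)}$ increases in $x$. By Markov's inequality, there are events $\Omega_m$ with $\mathbb P(\Omega_m)\to1$ on which
\[
\pm z^{(j)}(t,x)\ge\tfrac12\kappa^3\qquad\text{for }\pm x\ge R,\quad|t|\le T,\quad j\le m+1.
\]
This proves the last assertion. It also allows us to apply Lemma~\ref{lem:area} to every iterate on $\Omega_m$.

\emph{Summation.} Put $\delta=1/(2\kappa^2)$ and $\mathcal E_j=\mathcal I_{j+1}-\mathcal I_j+\delta\mathcal J_j$. By \eqref{Hmax} and \eqref{area},
\[
\E\,\mathbf 1_{\Omega_m}|\mathcal J_j(t)|\lesssim(\log\kappa)^C,\qquad
\E\,\mathbf 1_{\Omega_m}|\mathcal E_j(t)|\lesssim\kappa^{-9/4}(\log\kappa)^C.
\]
Let $t_j=-t_*+j\delta$, $\varrho=\rho_{1/\kappa}$, and $G_j=\int\varrho(t-t_j)\mathcal I_j(t)\,dt$. On $\Omega_m$,
\[
G_{j+1}-G_j=\int_0^\delta\!\!\int\bigl[\varrho(t+s-t_{j+1})-\varrho(t-t_{j+1})\bigr]\mathcal J_j(t)\,dt\,ds
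+\int\varrho(t-t_{j+1})\mathcal E_j(t)\,dt.
\]
The $L^1(\Omega_m)$ norm of the right side is $\lesssim(\kappa\delta^2+\kappa^{-9/4})(\log\kappa)^C$. That of $G_j-\mathcal I_j(t_j)$ is $\lesssim\kappa^{-1}(\log\kappa)^C$. Since $m=2t_*\kappa^2$ and $t_m=0$, we obtain
\[
\E\,\mathbf 1_{\Omega_m}|\mathcal I_m(0)-\mathcal I_0(-t_*)|\lesssim\kappa^{-1/4}(\log\kappa)^C.\qedhere
\]
\end{proof}

\subsection{Recovery of the solution}

\begin{proposition}\label{prop:unique}
Let $h$ and $\hat h$ be admissible solutions on one probability space. If $h(0,\cdot)=\hat h(0,\cdot)$ almost surely, then $h=\hat h$ almost surely.
\end{proposition}
\begin{proof}
The substitution $h_i(t,x)\mapsto-h_{-i}(-t,x)$ maps admissible solutions to admissible solutions, with $c_i$ replaced by $-c_{-i}$. So it suffices to treat $t\le0$. Write $y_i=y_i^\lambda$ and $z_i=y_i^\mu$, and use hats for the quantities belonging to $\hat h$.

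\emph{Equality up to translation.} The random variable $\mathcal I_m(0)$ depends only on the initial data. Apply Proposition~\ref{prop:approx} to a countable dense family of functions $\chi$. Almost surely, at each rational $t<0$,
\[
y_i\circ z_i^{-1}=\hat y_i\circ\hat z_i^{-1}\quad\text{for every }i.
\]
Thus $\hat y_i=y_i\circ f_i$ and $\hat z_i=z_i\circ f_i$ for increasing $C^1$ diffeomorphisms $f_i$.

The function $k_i=z_i-y_i$ is strictly increasing, by Lemma~\ref{lem:order}. By \eqref{adef},
\[
\frac{\px z_i}{\px y_i}=2e^{k_{i+1}-k_i},
\]
and the same identity holds with hats. It follows that $\hat k_{i+1}=k_{i+1}\circ f_i$. But also $\hat k_{i+1}=k_{i+1}\circ f_{i+1}$. Hence all the $f_i$ equal one function $f$. Since $\prod\px y_i=\prod\px\hat y_i=1$, we get $f'=1$.

Put $\bar y=\sum y_i$. The arithmetic--geometric mean inequality gives $\px\bar y\ge n$. The equation $\bar y(t,\gamma(t))=\sum\hat y_i(t,0)$ therefore defines a continuous function $\gamma$ with $\gamma(0)=0$. The functions $y_i$ determine $h$ through \eqref{adef}. By continuity, for all $t\le0$,
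\begin{equation}\label{shift}
\hat y_i(t,x)=y_i(t,x+\gamma(t)),\qquad\hat h(t,x)=h(t,x+\gamma(t)).
\end{equation}

\emph{The translation vanishes.} Set $\Theta(t,s)=\int\rho(x-s)\bar y(t,x)\,dx$, so that $\partial_s\Theta\ge n$. By \eqref{ylax}, its time derivative is
\[
F(t,s)=\sum_i\int\rho(x-s)\bigl(g_i^\lambda\,\px M_i+a_i^\lambda a_{i+1}^\lambda\bigr)\,dx.
\]
For bounded $s$, the function $F(t,\cdot)$ is Lipschitz with a constant $\Lambda(t)$ that is locally integrable. By \eqref{shift} and the pathwise definition \eqref{Mdef},
\[
\hat\Theta(t,0)=\Theta(t,\gamma(t)),\qquad\hat F(t,0)=F(t,\gamma(t))\quad\text{for almost every }t\le0.
\]
Consequently
\[
n|\gamma(t)|\le|\hat\Theta(t,0)-\Theta(t,0)|\le\int_t^0\Lambda(t')|\gamma(t')|\,dt'.
\]
Gronwall's inequality gives $\gamma=0$.
\end{proof}

\section{The Galerkin limit and the global flow}\label{sec:flow}
We show that limit points of \eqref{Gal} are admissible solutions. Uniqueness then gives convergence and the group. The last subsection identifies the nonlinear term.

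\subsection{The truncation error}
For $q=\px h^{N,L}$, equation \eqref{Gal} is a finite-dimensional system. It conserves $\int q$ and $\int|q|^2$, so its solutions are global. Its linear part is skew-symmetric, and its nonlinear part is $\px$ applied to a gradient. The vector field is therefore divergence-free. Hence the initial law, whose density is proportional to $\exp(-\|q-c\|_2^2/2\sigma^2)$, is invariant.

Fix $i$ and omit it from the notation. With $P_{>N}=I-P_{\le N}$, we have
\begin{equation}\label{GalCH}
\pt Z=\px(Z\theta_x)-Z\,P_{>N}(\theta_x\phi_x).
\end{equation}
At each time, $\theta_x$ and $\phi_x$ are independent stationary Gaussian fields of size $\OO(N^{1/2})$. Also $h(t,x)-h(t,x')=\OO(|x-x'|^{1/2})$ for $|x-x'|\le1$, uniformly in $N$ and $L$.

\begin{lemma}\label{lem:trunc}
Let $0<\ell\le1$ and $L\ge4\ell$, and let $f\in C_c^1(x_0-\ell,x_0+\ell)$. For large $N$ and every $t$,
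\[
Z(t,x_0)^{-1}\int fZ\,P_{>N}(\theta_x\phi_x)\,dx=\OO\bigl(N^{-1/4}\|f\|_{C^1}\bigr),
\]
uniformly in $L$, $t$, and $x_0$.
\end{lemma}
\begin{proof}
We may assume $x_0=0$ and $\|f\|_{C^1}=1$. Regard $g=fZ/Z(t,0)$ as a function on $\mathbb T_L$, identified with $[-L/2,L/2]$. The quantity to be bounded is $\int_{\mathbb T_L}\theta_x\phi_xP_{>N}g$. Given $\phi_x$, it is Gaussian with standard deviation $\lesssim\|\phi_xP_{>N}g\|_2$. Its mean is zero, since $P_{>N}\phi_x=0$.

Put
\[
\|F\|_{(4)}=\|\langle x\rangle^{1/2}F\|_4,\qquad\|F\|_{(8)}=\|\langle x\rangle^{3/4}F\|_8.
\]
If $\zeta$ is a stationary field with $\zeta(0)=\OO(A)$, H\"older's inequality gives
\begin{equation}\label{holder}
\|\zeta F\|_2\le\OO(A)\|F\|_{(4)},\qquad\|\zeta F\|_{(4)}\le\OO(A)\|F\|_{(8)}.
\end{equation}
The weights $\langle x\rangle^2$ and $\langle x\rangle^6$ belong to the Muckenhoupt classes $A_4$ and $A_8$, uniformly in $L$. The conjugate function is bounded on $L^p$ with an $A_p$ weight \cite{HMW}. Hence Fourier projections onto half-lines are uniformly bounded in both norms. The identity
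\[
\xi^{-1}\mathbf 1_{\xi>K}=K^{-1}\mathbf 1_{\xi>K}-\int_K^\infty s^{-2}\mathbf 1_{\xi>s}\,ds
\]
then gives $\|P_{>K}F\|\lesssim K^{-1}\|P_{>K}F_x\|$ in both norms.

Take $K=N^{1/2}$ and $\e=1/K$. Writing $g=(g-g^\e)+g^\e$, we obtain $\|P_{>K}g\|_{(8)}=\OO(K^{-1/2})$. By the Fourier supports,
\[
P_{>N}(g\phi_x)=P_{>N}\bigl(g\,P_{>N-K}\phi_x\bigr)+P_{>N}\bigl(P_{>K}g\cdot P_{\le N-K}\phi_x\bigr).
\]
Since $\phi_x$ has no frequencies above $N$, the field $P_{>N-K}\phi_x$ is $\OO(K^{1/2})$. By \eqref{holder}, both terms are $\OO(N^{1/4})$ in $\|\cdot\|_{(4)}$. The difference $g_x-g\phi_x$ is $\OO(1)$ in that norm. Therefore $\|P_{>N}g\|_{(4)}=\OO(N^{-3/4})$, and \eqref{holder} gives $\|\phi_xP_{>N}g\|_2=\OO(N^{-1/4})$.
\end{proof}

\subsection{Construction of the group}
Let $N_k\to\infty$, and assume either $L_k=L<\infty$ or $L_k\to L=\infty$. Write $h^k=h^{N_k,L_k}$.

\begin{lemma}\label{lem:limit}
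The sequence $h^k$ is tight in $C([-T,T];C^\alpha[-R,R])$ for all $T,R$ and $\alpha<\frac12$. Every limit in law is an admissible solution whose one-time laws equal $\W_L$.
\end{lemma}
\begin{proof}
Take $f=\rho_\delta(\cdot-x)$ with $\delta$ small. By \eqref{GalCH}, Lemma~\ref{lem:trunc}, and conditioning on $\phi_x$,
\[
\pt\log\int fZ=\OO(\delta^{-2}),\qquad\log\int fZ-\phi(t,x)=\OO(\delta^{1/2}).
\]
Choosing $\delta=|t-t'|^{2/5}$ gives, for small increments,
\[
h^k(t,x)-h^k(t',x')=\OO\bigl(|t-t'|^{1/5}+|x-x'|^{1/2}\bigr).
\]
Rectangular increments are bounded by the smaller of these two terms. Since $h^k(0,0)=0$, Kolmogorov's criterion gives tightness.

For fixed $x$, we have $h^k(0,x)-h_0^{L_k}(x)=\OO(N_k^{-1/2})$. Thus
\begin{equation}\label{data}
h^k(0,\cdot)\longrightarrow h_0^L\quad\text{locally uniformly, in probability.}
\end{equation}
By the invariance of the Galerkin law, every limit $h$ has one-time laws $\W_L$.

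Let $f\in C_c^\infty$ be supported in a short interval about $x_0$. The functional
\[
\Lambda_\e(h)=\int f\,[Z(t)-Z(0)]\,dx+\int_0^t\!\!\int f'Z\,\px\theta^\e\,dx\,ds
\]
is continuous on $C(\R^2;V)$. For $h^k$, conditioning on $\phi_x$ gives
\[
Z(s,x_0)^{-1}\int f'Z\,\px(\theta-\theta^\e)\,dx=\OO(\e^{1/2}).
\]
With \eqref{GalCH} and Lemma~\ref{lem:trunc}, this yields
\[
|\Lambda_\e(h^k)|\le\sup_{|s|\le|t|}Z^k(s,x_0)\cdot\OO\bigl(\e^{1/2}+N_k^{-1/4}\bigr).
\]
The supremum is tight. Hence $\Lambda_\e(h)\to0$ in probability as $\e\to0$. By \eqref{Mbound}, the resulting identity is $\pt Z=\px^2M$, integrated in time and tested against $f$. Countably many pairs $(f,t)$ suffice.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:line} and~\ref{thm:circle}, except for part (4)]
We use the argument of Gy\"ongy and Krylov \cite{GK}. Take two subsequences of $h^k$. Their joint laws are tight. By Lemma~\ref{lem:limit} and \eqref{data}, every limit is a pair of admissible solutions with equal initial data. By Proposition~\ref{prop:unique}, the two solutions coincide. Thus $h^k$ is Cauchy in probability. Interleaving two sequences shows that the limit does not depend on $(N_k,L_k)$.

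Each $h^k$ is a Borel function of $h_0^L$. So the limit has the form $h=\mathcal S_Lh_0^L$ with $\mathcal S_L$ Borel, and we put $\mathcal S=\mathcal S_\infty$. This proves part (3) and the invariance in part (1).

Let $\hat h$ be admissible with $\hat h(0,0)=0$. Its initial law is at most $C\W_L$, so $\mathcal S_L(\hat h(0,\cdot))$ is also admissible. Proposition~\ref{prop:unique} gives part (2). Applying part (2) to $h(t+s,x)-h(s,0)$ gives the group law.

Finally, let $L_k\to\infty$. Choose $N_k\to\infty$ so large that $h^{N_k,L_k}-\mathcal S_{L_k}h_0^{L_k}\to0$ in probability. Part (3) of Theorem~\ref{thm:line} then gives $\mathcal S_{L_k}h_0^{L_k}\to\mathcal Sh_0$.
\end{proof}

\subsection{Identification of the nonlinear term}
To pass from the second form of \eqref{CH} to the first, we must remove a cubic error. It is not small at a fixed time, but it oscillates in time.

\begin{proof}[Proof of part (4)]
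Let $h=\mathcal S_Lh_0^L$. Fix $\chi\in C_c^\infty(\R^2)$ whose spatial support lies in an interval shorter than $L/2$. For a family of fields $\Psi_\e$, put
\[
\|\Psi\|_\chi=\limsup_{\e\to0}\Bigl\|\iint\chi\Psi_\e\,dx\,dt\Bigr\|_{L^2(\mathbb P)}.
\]
Call the family \emph{negligible} if this number is zero. We must show that $\pt\phi_i-\px^2\theta_i-\px\theta_i^\e\,\px\phi_i^\e$ is negligible.

\emph{Two variance bounds.} Suppose that $\Psi_\e(t,x)=\OO(1)$ has mean zero and depends only on the increments of $h(t,\cdot)$ within distance $C\e$ of $x$. Then $\int\chi\Psi_\e\,dx$ has variance $O(\e)$, so $\Psi$ is negligible.

Next, rescale around $(t,x)$ by setting
\[
b(s)=\e^{-1/2}\bigl[h(t,x+\e s)-h(t,x)-c\e s\bigr].
\]
On bounded intervals, for small $\e$, this has the law of $\sigma B$. Let $K$ be a centered square-integrable function of the increments of $b$ on a bounded interval, and let $K_s$ be its translates. Computing the variance at a fixed time gives
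\begin{equation}\label{fluct}
\|\e^{-1/2}K(b)\|_\chi\le C_\chi\|K\|_*,\qquad\|K\|_*^2=\int_\R\operatorname{Cov}(K,K_s)\,ds.
\end{equation}
For $K=\int k\cdot db$, we have $\|K\|_*=\sigma|\int k|$. If $K$ lies in the third Wiener chaos with symmetric kernel $k$, then $\|K\|_*$ is a constant times $\|\hat k\|_{L^2(\Sigma)}$, where $\Sigma=\{\xi_1+\xi_2+\xi_3=0\}$.

\emph{Reduction to the third chaos.} Put $l_i=\log Z_i^\e$ and $\nu_i=\px M_i^\e/Z_i^\e$. Definition~\ref{def} gives
\begin{equation}\label{logeq}
\pt l_i=\px\nu_i+\nu_i\,\px l_i.
\end{equation}
We have $l_i-\phi_i=\OO(\e^{1/2})$. The first variance bound applies to $\nu_i-\px\theta_i^\e$, with $\px\chi$ in place of $\chi$. So it remains to treat
\[
E_\e=\nu_i\,\px l_i-\px\theta_i^\e\,\px\phi_i^\e.
\]
The conditional mean of $E_\e$ given the increments of $\phi_i$ is a constant times $\px(l_i-\phi_i^\e)$. This is the derivative of a stationary field, so $\E E_\e=0$.

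Let $b^\theta=b_{i+1}+b_i$, and let $b^\phi$ be $b_{i+1}-b_i$ minus its average against $\rho$. Taylor expansion of the exponential gives $E_\e=\e^{-1/2}K+\OO(1)$, where
\[
K=\int\rho\,db^\phi\int\rho\,b^\phi\,db^\theta-\frac12\int\rho\,db^\theta\int\rho'(b^\phi)^2\,ds.
\]
The remainder is centered and local, and hence negligible. The variable $K$ lies in the sum of the first and third chaoses. Its first-chaos part is $\int k\,db^\theta$ with $\int k=0$. This is because $\int\rho\,b^\phi=0$, the function $\rho'$ is odd, and $\E\,b^\phi(s)^2$ is even. By \eqref{fluct}, only the third-chaos part remains.

\emph{Time derivatives.} Put $\mathbf h=(S-I)^{-1}\Pi l$. By \eqref{logeq},
\[
\px\mathbf h=\px h^\e+\OO(1),\qquad\pt\mathbf h=J\px^2h^\e+\OO(\e^{-1}).
\]
For $k_1,k_2,k_3\in C_c^\infty(\R;V)$, define
\[
\zeta_j=\e^{1/2}\int k_j(s)\cdot\px\mathbf h(t,x+\e s)\,ds,\qquad
G_j=\int(\rho*k_j)\cdot db,\qquad G_j'=-\int(\rho*Jk_j'')\cdot db.
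\]
Then $\zeta_j=G_j+\OO(\e^{1/2})$ and $\e^2\pt\zeta_j=G_j'+\OO(\e^{1/2})$. Let $Q$ be the cubic polynomial for which $Q(G)$ is the Wick product ${:}G_1G_2G_3{:}$. We obtain
\[
\e^{3/2}\pt Q(\zeta)=\e^{-1/2}K'+\OO(1),\qquad
K'={:}G_1'G_2G_3{:}+{:}G_1G_2'G_3{:}+{:}G_1G_2G_3'{:}.
\]
The Wick contractions cancel because $J\partial_s^2$ is skew-symmetric. The left side is negligible, by integration by parts in $t$. It has mean zero, because $\E Q(\zeta)$ does not depend on $t$. The remainder is therefore centered and local. Thus $\e^{-1/2}K'$ is negligible.

\emph{Density.} Before symmetrization, the kernel of $K'$ has Fourier transform proportional to
\[
\hat\rho(\xi_1)\hat\rho(\xi_2)\hat\rho(\xi_3)\,
\bigl(\xi_1^2J_1+\xi_2^2J_2+\xi_3^2J_3\bigr)\,\hat k_1\otimes\hat k_2\otimes\hat k_3,
\]
where $J_j$ acts on the $j$th factor. For odd $n$, the map $J$ is invertible. The functions $\xi_1^2,\xi_2^2,\xi_3^2$ are linearly independent on $\Sigma$. So every eigenvalue of the matrix in parentheses is a nonzero quadratic form on $\Sigma$, and the whole multiplier is invertible almost everywhere on $\Sigma$.

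An element of $L^2(\Sigma)$ orthogonal to all these kernels must therefore vanish. Hence linear combinations of the variables $K'$ approximate the third-chaos part of $K$ in $\|\cdot\|_*$. By \eqref{fluct}, $E_\e$ is negligible.

Finally, $\px\theta_i^\e\,\px\phi_i^\e=(q_{i+1}^\e)^2-(q_i^\e)^2$. Applying $(S-I)^{-1}$ and $\px$, and using a partition of unity, gives part (4).
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Am} L. Ambrosio, Transport equation and Cauchy problem for BV vector fields, \emph{Invent. Math.} 158 (2004).
\bibitem{Bi} G. Birkhoff, Extensions of Jentzsch's theorem, \emph{Trans. Amer. Math. Soc.} 85 (1957).
\bibitem{Bo} J. Bourgain, Periodic nonlinear Schr\"odinger equation and invariant measures, \emph{Comm. Math. Phys.} 166 (1994).
\bibitem{CL} C. Charlier and J. Lenells, Miura transformation for the ``good'' Boussinesq equation, \emph{Stud. Appl. Math.} 152 (2024).
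\bibitem{CS} M. Chen and M. Shan, Endpoint well-posedness for the Boussinesq equation, arXiv:2610.34793.
\bibitem{CGS} I. Corwin, Y. Gu, and E. Sorensen, Periodic Pitman transforms and jointly invariant measures, preprint (2024).
\bibitem{CrS} D. Croydon and M. Sasada, Detailed balance and invariant measures for discrete KdV- and Toda-type systems, preprint (2020).
\bibitem{DNY} Y. Deng, A. Nahmod, and H. Yue, Random tensors, propagation of randomness, and nonlinear dispersive equations, \emph{Invent. Math.} 228 (2022).
\bibitem{FG} A. Fordy and J. Gibbons, Factorization of operators II, \emph{J. Math. Phys.} 22 (1981).
\bibitem{Gr} A. Gr\"unrock, On the Cauchy- and periodic boundary value problem for a certain class of derivative nonlinear Schr\"odinger equations, arXiv:math/0006195.
\bibitem{GP} M. Gubinelli and N. Perkowski, Energy solutions of KPZ are unique, \emph{J. Amer. Math. Soc.} 31 (2018).
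\bibitem{GK} I. Gy\"ongy and N. Krylov, Existence of strong solutions for It\^o's stochastic equations via approximations, \emph{Probab. Theory Related Fields} 105 (1996).
\bibitem{HG} B. Harrop-Griffiths, On the long wave limit of the good Boussinesq equation, arXiv:2610.24831.
\bibitem{Ho} E. Hopf, An inequality for positive linear integral operators, \emph{J. Math. Mech.} 12 (1963).
\bibitem{HMW} R. Hunt, B. Muckenhoupt, and R. Wheeden, Weighted norm inequalities for the conjugate function and Hilbert transform, \emph{Trans. Amer. Math. Soc.} 176 (1973).
\bibitem{JS} R. Jerrard and D. Smets, On the motion of a curve by its binormal curvature, \emph{J. Eur. Math. Soc.} 17 (2015).
\bibitem{KL} V. Kalantarov and O. Ladyzhenskaya, The occurrence of collapse for quasilinear equations of parabolic and hyperbolic types, \emph{J. Soviet Math.} 10 (1978).
\bibitem{KMV} R. Killip, J. Murphy, and M. Vi\c san, Invariance of white noise for KdV on the line, \emph{Invent. Math.} 222 (2020).
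\bibitem{KV} R. Killip and M. Vi\c san, KdV is well-posed in $H^{-1}$, \emph{Ann. of Math.} 190 (2019).
\bibitem{Kis} N. Kishimoto, Sharp local well-posedness for the ``good'' Boussinesq equation, \emph{J. Differential Equations} 254 (2013).
\bibitem{Kl} F. Klaus, A priori estimates for a quadratic dNLS, arXiv:2305.11524.
\bibitem{Mi} T. Miwa, On Hirota's difference equations, \emph{Proc. Japan Acad. Ser. A} 58 (1982).
\bibitem{OY} N. O'Connell and M. Yor, Brownian analogues of Burke's theorem, \emph{Stochastic Process. Appl.} 96 (2001).
\bibitem{Oh} T. Oh, Invariance of the white noise for KdV, \emph{Comm. Math. Phys.} 292 (2009).
\bibitem{OTW} T. Oh, N. Tzvetkov, and Y. Wang, Solving the 4NLS with white noise initial data, \emph{Forum Math. Sigma} 8 (2020).
\bibitem{QV} J. Quastel and B. Valk\'o, KdV preserves white noise, \emph{Comm. Math. Phys.} 277 (2008).
\bibitem{NLS} \emph{Cubic NLS on the circle with white-noise initial data: a strong solution}, arXiv:2612.12903.
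\end{thebibliography}

\end{document}
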